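\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\rej}{\mathrm{rej}}
\newcommand{\start}{\mathrm{start}}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\title{Quantum Logarithmic Space without Promises}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The known complete problems for bounded-error quantum logarithmic space are promise problems, whose algorithms may behave arbitrarily on borderline inputs. We show that the promise can always be removed. The class $\cl{BQL}$ has a complete \emph{language}, and every promise problem solvable in quantum logarithmic space is solved by a language in $\cl{BQL}$. The proof approximates the acceptance probability of any quantum logarithmic-space computation pseudodeterministically, in quantum logarithmic space. As consequences, bounded-error quantum space has a tight hierarchy without advice, and $\cl{BQL}=\cl{BPL}$ holds if and only if well-conditioned matrices can be approximately inverted in classical logarithmic space. We also obtain complete languages and tight hierarchies for classical space with post-selection and for bounded-error classical space with no time bound.
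\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Promise problems.}
A bounded-error machine for a language must keep its acceptance probability away from $1/2$ on every input. This condition is undecidable, so the usual constructions of complete problems and hierarchy theorems do not apply. The customary remedy is to pass to promise problems, where nothing is required on borderline inputs. It is not known in general whether this changes the theory. Neither $\cl{BPP}$ nor $\cl{BQP}$ is known to have a complete language, and $\cl{BQP}=\cl{BPP}$ is not known to imply the same equality for promise problems. For probabilistic polynomial time, the obstacle would disappear if acceptance probabilities could be approximated \emph{pseudodeterministically}, that is, by an algorithm that returns one fixed approximation with high probability \cite{GG11,LOS21,DPVV22}. No such algorithm is known.

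\paragraph{Space-bounded quantum complexity classes.}
Watrous \cite{Wat99,Wat03} showed that quantum space $s$ can be simulated in deterministic space $O(s^2)$. Whether bounded-error classical machines can do it in space $O(s)$, in particular whether $\cl{BQL}=\cl{BPL}$, is the central question of the area. The main evidence for a quantum advantage is Ta-Shma's algorithm for inverting well-conditioned matrices \cite{TaS13}, together with the completeness of this and related problems \cite{FL18,FR21,GRZ21}. All these problems have promises. Apers and Edenhofer \cite{AE25} drew attention to this point and proposed the first candidate language for separating $\cl{BQL}$ from $\cl{BPL}$, which was not shown to be complete. It thus remained possible that $\cl{BQL}=\cl{BPL}$ although matrix inversion has no classical logarithmic-space algorithm.

The situation for hierarchy theorems is similar. Watrous's simulation separates space bounds that are more than quadratically apart, and padding as in \cite{KV87} lowers the exponent $2$ to $1+\varepsilon$. The finer space hierarchies of Kinne and van Melkebeek \cite{KvM10}, for randomized and other semantic models, give the stronger machine one bit of advice.

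For some neighbouring classes these questions have been settled by identifying the class with a syntactic one. Le Gall, Nishimura and Yakary{\i}lmaz \cite{LNY21} proved that quantum logarithmic space becomes $\cl{PL}$ if post-selection is allowed, or if the time bound is dropped. A recent preprint \cite{Ope26} proves $\cl{BPL}=\cl{L}$. No such identification is known for $\cl{BQL}$. Nor is one known for the classical post-selected class $\cl{PostBPL}$ or for the class $\cl{BPL}(\infty)$ with no time bound, both of which contain $\cl{NL}$.

\paragraph{Our results.}
Let $\cl{prBQL}$ be the promise version of $\cl{BQL}$ (see Section~\ref{sec:prelim} for definitions).

\begin{mainthm}
There is a language in $\cl{BQL}$ to which every problem in $\cl{prBQL}$ reduces by a logarithmic-space many-one reduction. In particular, $\cl{BQL}$ has a complete language, and every problem in $\cl{prBQL}$ agrees on its promise with a language in $\cl{BQL}$.
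\end{mainthm}

Thus $\cl{BQL}$ is a syntactic class: composing clocked reductions with one fixed machine gives an effective list of bounded-error machines that decide exactly the languages in $\cl{BQL}$. Section~\ref{sub:additional} gives three further results.
\begin{itemize}
\item Every quantum logarithmic-space algorithm for approximating a number can be made pseudodeterministic.
\item $\cl{BQL}=\cl{BPL}$ if and only if Ta-Shma's algorithm can be dequantized. The language and promise versions of the central question are the same question.
\item $\cl{BQSPACE}(s')\subsetneq\cl{BQSPACE}(s)$ whenever $s$ is space-constructible and $\log n\le s'(n)=o(s(n))$. This matches the deterministic space hierarchy theorem and uses no advice.
\end{itemize}
In Section~\ref{sec:related} we prove the analogues of the Main Theorem and of the hierarchy for $\cl{PostBPL}$ and $\cl{BPL}(\infty)$. All results are unconditional, and none of the proofs uses \cite{Ope26}. We do not decide whether $\cl{BQL}=\cl{BPL}$.

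\paragraph{Overview of our techniques.}
An acceptance probability is an entry of a matrix power $A^T$. Rounding an estimate of it to a grid gives a fixed answer unless the true value is close to a grid point. Most shifts of the grid avoid this, as in the algorithm of Saks and Zhou \cite{SZ99}, so $O(\log n)$ random bits suffice to fix the answer \cite{TaS13,GL19}. The difficulty is to agree on \emph{one} shift. Testing whether a shift is good is again a comparison of an estimate with a threshold, and has borderline cases of its own.

We break this circle by induction on time. Suppose that we hold a shift that is good for all entries of $A,\ldots,A^t$. It gives access to a fixed, coarse approximation of these matrices. First, we show that exact classical arithmetic turns the coarse approximation into a much finer one, which also covers $A^{t+1}$ (Section~\ref{sub:refine}). Second, we use the finer approximation to select, by a deterministic rule, a shift that is good for $A,\ldots,A^{t+1}$ (Section~\ref{sub:shift}). The old shift and the old approximation are then discarded. Since the new shift lets us read the new approximation directly from the quantum computation, neither space nor error accumulates. Third, we implement the procedure on a quantum machine, which is never asked a borderline question (Section~\ref{sub:qtm}).

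Passing a short summary from one time step to the next follows the pattern of inductive counting \cite{Imm88,Sze88}. The refinement is a step of Richardson iteration, brought to this area in \cite{AKM20} and used in \cite{CDST23,PP23} to recover the precision lost in Saks--Zhou rounding. Local checks of tables of estimated probabilities appear in \cite{CH20,PRZ23}. Our contribution is to use refinement to choose the next shift canonically.

\section{Preliminaries}\label{sec:prelim}

We work with the machine models of \cite{LNY21} and recall what we need. For a vector or matrix, $\|\cdot\|$ is the largest absolute value of an entry. Hence $\|BC\|\le m\|B\|\|C\|$ for $m\times m$ matrices.

\subsection{Space-bounded probabilistic Turing machines}

A probabilistic Turing machine (PTM) has a read-only input tape and a work tape, and its transitions have probability $0$, $1/2$ or $1$. A \emph{transducer} is a deterministic machine with a write-only output tape that does not count as space. A constant number of logarithmic-space transducers can be composed in logarithmic space, by recomputing each intermediate symbol when it is needed. The product of two \emph{dyadic} numbers (finite binary fractions) and the sum of polynomially many can be computed exactly in logarithmic space.

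A promise problem is a pair of disjoint sets of yes-instances and no-instances. A machine \emph{solves} it if it accepts every yes-instance, and rejects every no-instance, with probability at least $2/3$. A language is the special case in which every string is a yes-instance or a no-instance. The class $\cl{BPL}$ consists of the languages solved by polynomial-time logarithmic-space PTMs. Allowing expected exponential time gives $\cl{BPL(exp)}$, and dropping the time bound gives $\cl{BPL}(\infty)$.

The prefix $\cl{pr}$ denotes the corresponding class of promise problems. A language $U$ is \emph{hard} for such a class if, for every problem in it, some logarithmic-space transducer maps the yes-instances into $U$ and the no-instances outside $U$.

\subsection{Turing machines with post-selection}

A PostPTM is a PTM with a third halting state, called non-postselecting. Its probabilities of acceptance and rejection are conditioned on avoiding this state, an event that must have positive probability on every yes-instance and no-instance. Polynomial-time logarithmic-space PostPTMs define $\cl{PostBPL}$ and $\cl{prPostBPL}$.

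\subsection{Space-bounded quantum Turing machines}

A quantum Turing machine (QTM) is a classical machine that controls a tape of qubits through a constant number of heads. In each step it may apply one of finitely many gates with algebraic entries, or measure in the computational basis and use the outcome. In particular, it can toss coins and reset qubits. Both classical cells and qubits count as space.

For $s(n)\ge\log n$, the class $\cl{BQSPACE}(s)$ consists of the languages solved by QTMs that use space $O(s)$ and time $2^{O(s)}$ on every run. We put $\cl{BQL}=\cl{BQSPACE}(\log n)$. This class is closed under complement and under logarithmic-space reductions.

A machine computes a function $f$ \emph{canonically} if, on every input $x$, it outputs $f(x)$ with probability at least $2/3$. Our functions have values of $O(\log n)$ bits, so the error can be made exponentially small by bitwise majority votes. We use one quantum algorithm as a black box.

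\begin{fact}[Ta-Shma \cite{TaS13}; see also \cite{FR21}]\label{fact:inv}
There is a polynomial-time logarithmic-space QTM with the following property. Its input is a square dyadic matrix $C$, indices $i,j$, and an integer $\kappa$ in unary. If all singular values of $C$ lie in $[1/\kappa,\kappa]$, then with probability at least $2/3$ it outputs a number within $1/\kappa$ of $C^{-1}(i,j)$.
\end{fact}

\section{Main Result}\label{sec:main}

An \emph{instance} is a tuple $w=(A,1^T,1^K,i,j)$, where $A$ is an $m\times m$ real dyadic matrix, $T,K\ge1$, and $i,j$ are indices. It is \emph{tame} if $\|A^k\|\le K$ for $1\le k\le T$. We begin with the easy part, a standard reduction to matrix powering (compare \cite{Wat03,FR21}), in the form needed later.

\begin{theorem}\label{thm:reduction}
For every QTM $M$ there is a transducer with the following property. Given $x$ and an integer $b\ge\log|x|$ that exceeds a constant depending on $M$, it uses space $O(b)$ and outputs a tame instance with $K=2^b$ and
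\[
|A^T(i,j)-p|\le 2^{-b}.
\]
Here $p$ is the probability that $M$ accepts $x$ within $2^b$ steps, before any classical or quantum work head reaches cell $\pm b$.
\end{theorem}

\begin{proof}
Consider the space spanned by two vectors $\ket{\acc},\ket{\rej}$ and the vectors $\ket{c,y}$, where $c$ is a classical configuration and $y$ is a basis state of the qubits, both confined to cells $-b,\ldots,b$. Its dimension is $2^{O(b)}$. Define a channel $\Phi$ that first measures $c$. If $c$ is rejecting or has a work head on cell $\pm b$, then $\Phi$ replaces the state by $\ket{\rej}$. Otherwise, if $c$ is accepting, it replaces the state by $\ket{\acc}$. In the remaining case it performs one step of $M$. The states $\ket{\acc}$ and $\ket{\rej}$ are left fixed. For $T=2^b+1$ and the initial basis state $\ket{\start}$,
\[
p=\bra{\acc}\,\Phi^T(\ket{\start}\bra{\start})\,\ket{\acc}.
\]

Let $C$ be the matrix of $\Phi$ in the basis of matrix units. Channels do not increase the trace norm, so $\|C^k\|\le1$ for all $k$. The real matrix
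\[
B=\begin{pmatrix}\operatorname{Re}C&-\operatorname{Im}C\\ \operatorname{Im}C&\operatorname{Re}C\end{pmatrix}
\]
has dimension $m=2^{O(b)}$, satisfies $\|B^k\|\le1$, and has $p$ as an entry $B^T(i,j)$. The entries of $B$ belong to a finite set of algebraic numbers that depends only on $M$. In space $O(b)$ we can therefore output a dyadic matrix $A$ with $\|A-B\|\le 2^{-b}/(2Tm^2)$. By induction on $k\le T$, the identity
\[
A^k-B^k=\sum_{l=0}^{k-1}A^l(A-B)B^{k-1-l}
\]
gives $\|A^k-B^k\|\le2^{-b}$ and $\|A^k\|\le2$.
\end{proof}

The substance of the Main Theorem is the next statement, which has no promise.

\begin{theorem}\label{thm:canonical}
There is a function $F$, computed canonically by a polynomial-time logarithmic-space QTM, such that for every instance $w$ one of the following holds:
\begin{itemize}
\item $F(w)$ is a number and $|F(w)-A^T(i,j)|\le1/K$;
\item $F(w)=\bot$ and $w$ is not tame.
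\end{itemize}
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
Let $U$ be the set of instances $w$ for which $F(w)$ is a number greater than $1/2$. By Theorem~\ref{thm:canonical}, $U\in\cl{BQL}$. Let $M$ solve a problem in $\cl{prBQL}$. Apply Theorem~\ref{thm:reduction} with $b=O(\log|x|)$ large enough that $b\ge4$ and $M$ is never cut off. The resulting instance $w$ is tame, and $F(w)$ is within $2\cdot2^{-b}\le1/8$ of the acceptance probability of $M$. So yes-instances are mapped into $U$ and no-instances outside $U$. The preimage of $U$ is a language in $\cl{BQL}$ that agrees with the problem on its promise.
\end{proof}

The next three subsections prove Theorem~\ref{thm:canonical}.

\subsection{Refining an approximation}\label{sub:refine}

We first show that a coarse approximation of \emph{all} powers up to $t$ determines a fine approximation of all powers up to $t+1$.

\begin{lemma}\label{lem:refine}
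Let $1\le t<T$ and $\|A\|\le K+2$. Let $Y_1,\ldots,Y_t$ be dyadic matrices with $\|Y_k-A^k\|\le\Delta$. Put $Y_0=I$ and
\begin{equation}\label{eq:refine}
Z_k=Y_k+\sum_{l=0}^{k-1}Y_{k-1-l}\,(AY_l-Y_{l+1})\quad(1\le k\le t),\qquad Z_{t+1}=AZ_t .
\end{equation}
Then $\|Z_k-A^k\|\le2Tm^3(K+2)^2\Delta^2$ for $1\le k\le t+1$. The matrices $Z_k$ can be computed exactly from $A,Y_1,\ldots,Y_t$ in logarithmic space.
\end{lemma}

\begin{proof}
Put $E_l=Y_l-A^l$. Then $E_0=0$ and $AY_l-Y_{l+1}=AE_l-E_{l+1}$. The following sum telescopes:
\[
\sum_{l=0}^{k-1}A^{k-1-l}(AE_l-E_{l+1})=A^kE_0-E_k=-E_k .
\]
Substituting $Y_{k-1-l}=A^{k-1-l}+E_{k-1-l}$ in \eqref{eq:refine}, we get for $k\le t$
\[
Z_k-A^k=\sum_{l=0}^{k-1}E_{k-1-l}\,(AE_l-E_{l+1}).
\]
Since $\|AE_l-E_{l+1}\|\le2m(K+2)\Delta$, the right side has norm at most $2Tm^2(K+2)\Delta^2$. Multiplying by $A$ costs another factor $m(K+2)$. Finally, each entry of each $Z_k$ is a signed sum of polynomially many products of at most four given numbers.
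\end{proof}

\subsection{Choosing a series of shifts}\label{sub:shift}

We describe the induction abstractly, since it is used again in Section~\ref{sec:related}. Suppose that an input $w$ of length $n$ determines the following.
\begin{itemize}
\item Positive integers $T,Q,K,H$, polynomially bounded in $n$ and computable in logarithmic space, where $H$ is a power of two. We put
\[
h=1/H,\qquad R=4Q,\qquad \Delta=Rh .
\]
\item Real vectors $X_0,\ldots,X_T$, called \emph{tables}. Their lengths are at most $Q$ and are computable in logarithmic space. The table $X_0$ is empty.
\end{itemize}
A table is \emph{bounded} if its norm is at most $K+2$. A \emph{refiner} is a logarithmic-space transducer that takes $w$, an integer $t<T$ and a dyadic vector $Y$, and satisfies the following: if $X_t$ is bounded and $\|Y-X_t\|\le\Delta$, then it outputs a dyadic vector $Z$ with $\|Z-X_{t+1}\|\le h$.

A \emph{query} is a triple $(t,e,u)$, where $e$ is an index of $X_t$ and $u$ is an integer with $|u|\le(K+2)H+R$. It is \emph{valid} if $X_t$ is bounded and $X_t(e)$ lies outside the open interval
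\[
I_u=\bigl(uh,\,(u+1)h\bigr).
\]
The correct answer to a valid query is ``above'' if $X_t(e)\ge(u+1)h$ and ``below'' if $X_t(e)\le uh$. Our oracle machine asks only valid queries; such reductions are called smart in \cite{GS88}.

\begin{lemma}\label{lem:shift}
If a refiner exists, then there is a deterministic polynomial-time logarithmic-space oracle machine $D$ with the following property. Given $w$ and an index $e_0$ of $X_T$, and as long as its queries are answered correctly, $D$ asks only valid queries. It then outputs either a multiple of $h$ within $2h$ of $X_T(e_0)$, or $\bot$. It outputs $\bot$ only if $\|X_t\|>K$ for some $t$.
\end{lemma}

\begin{proof}
Call a shift $r\in\{0,\ldots,R-1\}$ \emph{safe} for $X_t$ if no entry of $X_t$ lies in an interval $I_u$ with $u\equiv r\pmod R$.

Suppose that $X_t$ is bounded and $r$ is safe for it. Then every query $(t,e,u)$ with $u\equiv r\pmod R$ is valid. To \emph{read} the entry $e$ with shift $r$, ask all these queries, find the largest $u$ answered ``above'', and set $Y(e)=(u+1)h$. Because $X_t$ is bounded, the smallest permitted $u\equiv r$ is answered ``above'' and the largest is answered ``below''. Hence $Y(e)$ is defined, the query $(t,e,u+R)$ is answered ``below'', and
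\[
Y(e)\le X_t(e)\le(u+R)h<Y(e)+\Delta .
\]
The vector $Y$ depends only on $w$, $t$ and $r$, and any entry of it can be recomputed in logarithmic space.

The machine $D$ starts with $r=0$ and performs the following steps for $t=0,\ldots,T-1$.
\begin{enumerate}
\item Let $Y$ be the reading of $X_t$ with shift $r$, and let $Z$ be the output of the refiner on $(w,t,Y)$.
\item If $\|Z\|>K+1$, output $\bot$ and stop.
\item If $t=T-1$, output $h\lfloor Z(e_0)/h\rfloor$ and stop.
\item Find the least $r'\in\{0,\ldots,R-1\}$ such that, for every entry $z$ of $Z$,
\[
r'\not\equiv\lfloor z/h\rfloor-1,\ \lfloor z/h\rfloor,\ \lfloor z/h\rfloor+1\pmod R .
\]
Then replace $r$ by $r'$.
\end{enumerate}

We claim that at the start of round $t$, the table $X_t$ is bounded and $r$ is safe for it. This holds for the empty table. If it holds in round $t$, then all queries of that round are valid and $\|Z-X_{t+1}\|\le h\le1$. So if $D$ stops in Step~2, then $\|X_{t+1}\|>K$. Otherwise $X_{t+1}$ is bounded, and an output in Step~3 is within $2h$ of $X_T(e_0)$.

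Step~4 excludes at most $3Q<R$ residues, so $r'$ exists. Let $x$ be an entry of $X_{t+1}$, let $z$ be the corresponding entry of $Z$, and put $v=\lfloor z/h\rfloor$. Then $(v-1)h\le x<(v+2)h$. Thus $x\in I_u$ is possible only for $u\in\{v-1,v,v+1\}$, and none of these is congruent to $r'$. Hence $r'$ is safe for $X_{t+1}$, which proves the claim.

The vectors $Y$ and $Z$ are never stored. When an entry of $Z$ is needed, $D$ reruns the refiner. When the refiner needs a symbol of $Y$, $D$ reads the relevant entry again, keeping the old shift until Step~4 is finished. This composition has constant depth, and only $t$ and $r$ survive from one round to the next. So $D$ uses logarithmic space and polynomial time.
\end{proof}

\subsection{QTM part}\label{sub:qtm}

We now complete the proof of Theorem~\ref{thm:canonical}. Given an instance $w$, let $X_t$ list the entries of $A,A^2,\ldots,A^t$. Put $Q=Tm^2$, and let $H$ be the least power of two with
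\[
H\ge32\,Tm^3(K+2)^2Q^2 .
\]
Since $\Delta=4Qh$, we have $2Tm^3(K+2)^2\Delta^2\le h$. Lemma~\ref{lem:refine} therefore provides a refiner; for $t=0$ it simply outputs $A$.

Define $F(w)$ to be the output of the machine $D$ of Lemma~\ref{lem:shift}, with correct answers, for the index of $A^T(i,j)$. Every query is valid and so has exactly one correct answer. Thus $F$ is a well-defined function. As $2h\le1/K$, it satisfies the alternative in Theorem~\ref{thm:canonical}.

It remains to answer a valid query $(t,e,u)$. Let $C$ be the matrix with $(t+1)\times(t+1)$ blocks that has $I$ on the diagonal, $-A$ on the first superdiagonal, and zeros elsewhere. The $k$-th block superdiagonal of $C^{-1}$ consists of copies of $A^k$, so $X_t(e)$ is an entry of $C^{-1}$. Since $X_t$ is bounded, $\|C\|$ and $\|C^{-1}\|$ are at most $K+2$. All singular values of $C$ therefore lie in $[1/\kappa,\kappa]$ for
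\[
\kappa=\max\{(T+1)m(K+2),\,3H\}.
\]
By Fact~\ref{fact:inv}, a QTM estimates $X_t(e)$ to within $h/3$ with probability at least $2/3$. Comparing such an estimate with $(u+1/2)h$ gives the correct answer.

Let $N$ be a polynomial bound on the number of queries of $D$. Our QTM simulates $D$. It answers each query by a majority vote with error at most $1/(3N)$, resetting its qubits between runs. While all answers are correct, the next query is valid. By the union bound, the output is $F(w)$ with probability at least $2/3$. A clock and a space counter stop any run that exceeds the resource bounds after a wrong answer. This proves Theorem~\ref{thm:canonical}. \qed

\subsection{Additional results}\label{sub:additional}

\begin{corollary}\label{cor:approx}
Let $M$ be a polynomial-time logarithmic-space QTM. In each of the following cases, a function $f$ with the stated property is computed canonically by a polynomial-time logarithmic-space QTM.
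\begin{enumerate}
\item For a given positive polynomial $q$, the value $f(x)$ is within $1/q(|x|)$ of the acceptance probability of $M$ on every input $x$.
\item If $M$ outputs integers of $O(\log|x|)$ bits, then for every $x$ the integer $f(x)$ belongs to every interval that contains the output of $M$ with probability at least $2/3$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part follows from Theorems~\ref{thm:reduction} and~\ref{thm:canonical} with $b=O(\log|x|)$ large enough. For the second, use the first to obtain a canonically computed $g(x,v)$ within $1/7$ of the probability that $M$ outputs at most $v$. Let $f(x)$ be the least $v$ with $g(x,v)\ge1/2$. Suppose that $[\alpha,\beta]$, with integer endpoints, contains the output with probability at least $2/3$. Then $g(x,v)<1/2$ for $v<\alpha$, and $g(x,\beta)>1/2$. Hence $f(x)\in[\alpha,\beta]$.
\end{proof}

\begin{corollary}\label{cor:equiv}
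The following are equivalent: (a) $\cl{BQL}=\cl{BPL}$; (b) $\cl{prBQL}=\cl{prBPL}$; (c) Fact~\ref{fact:inv} holds with a PTM in place of the QTM. The same is true with deterministic machines in place of PTMs throughout.
\end{corollary}

\begin{proof}
If (a) holds, then $U\in\cl{BPL}$, and (b) follows from the hardness of $U$.

Suppose that (b) holds, and put $\epsilon=1/(3\kappa)$. Under the promise of Fact~\ref{fact:inv}, deciding whether $C^{-1}(i,j)$ is at least $(u+1)\epsilon$ or at most $u\epsilon$ is in $\cl{prBQL}$, hence in $\cl{prBPL}$. Run an amplified test for every integer $u$ with $|u|\le\kappa/\epsilon+1$, and output $u\epsilon$ for the largest $u$ answered ``at least''. With high probability this is within $2\epsilon$ of the entry, which gives (c).

Finally, Section~\ref{sub:qtm} uses qubits only through Fact~\ref{fact:inv}. So (c) implies $U\in\cl{BPL}$, and hence (a). The deterministic case is identical.
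\end{proof}

Given the equality $\cl{L}=\cl{BPL}$ of \cite{Ope26}, all six statements are equivalent to $U\in\cl{L}$.

For the hierarchy, a machine \emph{with advice} receives on a separate read-only tape a string that depends only on the input length. It needs to have bounded error only for that string.

\begin{theorem}\label{thm:hierarchy}
Let $s$ be space-constructible and let $\log n\le s'(n)=o(s(n))$. Then some language in $\cl{BQSPACE}(s)$ is not in $\cl{BQSPACE}(s')$, even if the latter machines receive $\lfloor n/2\rfloor$ bits of advice.
\end{theorem}

\begin{proof}
Fix a standard enumeration $D_1,D_2,\ldots$ of transducers in which each occurs infinitely often. We define a transducer $G$. On an input $x$ of length $n$ that begins with $1^e0$, where $e\ge1$, it computes $b=\lfloor s(n)/e\rfloor$ and simulates $D_e$ on $(x,b)$. If the simulation ends within space $s(n)$ and time $2^{s(n)}$, then $G$ repeats it and prints its output. In all other cases $G$ prints a fixed string. Let
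\[
L=\{x: G(x)\notin U\}.
\]
The transducer $G$ uses space $O(s)$ and its output has length $2^{O(s)}$. Since $U\in\cl{BQL}$, we have $L\in\cl{BQSPACE}(s)$.

Suppose that a QTM decides $L$ in space $O(s')$ and time $2^{O(s')}$, with advice strings $a_n$ of length $\lfloor n/2\rfloor$. Let $M$ be the QTM that simulates it, using the last $\lfloor n/2\rfloor$ bits of the input as advice. Let $D'$ be the transducer of Theorem~\ref{thm:reduction} for $M$. There is a constant $c$, depending only on $D'$, such that for all large $b\ge\log n$ the simulation of $D'$ takes space at most $cb$ and time at most $2^{cb}$.

Fix $e\ge c$ with $D_e=D'$. For large $n$, choose $x$ of length $n$ that begins with $1^e0$ and ends with $a_n$. Since $s'=o(s)$, the number $b$ exceeds $\log n$, the space used by $M$ on $x$, and the logarithm of its running time. Since $cb\le s(n)$, we have $G(x)=D'(x,b)$. On this input $M$ has the correct advice, so the proof of the Main Theorem shows that $G(x)\in U$ if and only if $x\in L$. This contradicts the definition of $L$.
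\end{proof}

\section{Related Results}\label{sec:related}

We turn to the classical classes studied in \cite{LNY21}. For these classes exponentially small probabilities matter, so we apply Lemma~\ref{lem:shift} to their logarithms.

\begin{theorem}\label{thm:classical}
The class $\cl{PostBPL}$ contains a language that is hard for $\cl{prPostBPL}$. The class $\cl{BPL(exp)}$ contains a language that is hard for $\cl{prBPL}(\infty)$.
\end{theorem}

The logarithms obey nonlinear recurrences. We handle this by adding the Jacobians to the tables. Cheng, Huang and Wu \cite{CHW26} use a similar simultaneous correction of values and Jacobian products to evaluate positive arithmetic circuits in low depth.

Suppose that an input of length $n$ determines polynomially bounded, logarithmic-space computable integers $T,K\ge1$ and $d_0,\ldots,d_T$. Suppose that it also determines a vector $x_0\in\mathbb R^{d_0}$ and smooth maps $f_k:\mathbb R^{d_k}\to\mathbb R^{d_{k+1}}$ for $0\le k<T$. For $k\le l$ put
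\[
f_{k,l}=f_{l-1}\circ\cdots\circ f_k,\qquad x_l=f_{0,l}(x_0),\qquad J_{k,l}=\mathrm Df_{k,l}(x_k),
\]
where $\mathrm D$ denotes the Jacobian and $f_{k,k}$ is the identity. We call this recurrence \emph{stable} if it satisfies two conditions.
\begin{enumerate}
\item[(S1)] We have $\|x_l\|\le K$ for all $l$. All first and second partial derivatives of all $f_{k,l}$ are everywhere at most $1$ in absolute value.
\item[(S2)] The vector $x_0$, and the values of $f_k$ and $\mathrm Df_k$ at dyadic points of norm at most $K+1$, can be approximated in logarithmic space to any inverse-polynomial accuracy.
\end{enumerate}

\begin{lemma}\label{lem:smooth}
For a stable recurrence, let $X_t$ list the entries of $x_l$ and $J_{k,l}$ for $0\le k<l\le t$, and let $Q$ be the length of $X_T$. These tables have a refiner whenever $H$ exceeds a sufficiently large polynomial in $n$.
\end{lemma}

\begin{proof}
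In this proof $O^*(\cdot)$ hides a polynomial in $n$ that does not depend on $H$. We may assume $\Delta\le1$, and we perform all evaluations from (S2) to accuracy $\Delta^2$. We are given $y_l$ and $G_{k,l}$ within $\Delta$ of $x_l$ and $J_{k,l}$, for $k<l\le t$. Put $G_{l,l}=I$, and compute $y_0$ within $\Delta^2$ of $x_0$.

Let $\epsilon_l=y_l-x_l$. By (S1) and Taylor's theorem,
\[
\rho_k:=f_k(y_k)-y_{k+1}=J_{k,k+1}\epsilon_k-\epsilon_{k+1}+O^*(\Delta^2).
\]
In particular $\rho_k=O^*(\Delta)$. For $0\le l\le t$ define $z_l=y_l+\sum_{k<l}G_{k+1,l}\,\rho_k$. Replacing $G_{k+1,l}$ by $J_{k+1,l}$ changes this sum by $O^*(\Delta^2)$. By the chain rule the sum then telescopes to $J_{0,l}\epsilon_0-\epsilon_l+O^*(\Delta^2)$. Hence $z_l=x_l+O^*(\Delta^2)$. It follows that
\[
z_{t+1}:=f_t(z_t)=x_{t+1}+O^*(\Delta^2),\qquad B_k:=\mathrm Df_k(z_k)=J_{k,k+1}+O^*(\Delta^2)\quad(k\le t).
\]

Next, for $k\le l\le t$ define
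\[
G'_{k,l}=G_{k,l}+\sum_{j=k}^{l-1}G_{j+1,l}\,(B_jG_{k,j}-G_{k,j+1}),\qquad G'_{k,t+1}=B_tG'_{k,t}.
\]
Fix $k$ and put $E_j=G_{k,j}-J_{k,j}$, so that $E_k=0$. The term in parentheses equals $J_{j,j+1}E_j-E_{j+1}+O^*(\Delta^2)$. As above, the sum is $-E_l+O^*(\Delta^2)$. Thus $G'_{k,l}=J_{k,l}+O^*(\Delta^2)$ for all $l\le t+1$.

The refiner outputs the $z_l$ and $G'_{k,l}$. It is a composition of a constant number of logarithmic-space transducers. Its error is $O^*(h^2)$, which is at most $h$ when $H$ is a large enough polynomial.
\end{proof}

To answer queries, we perturb one coordinate of the recurrence. For $0\le\eta\le1/2$, let $\pi_\eta(k,l,a,b)$ be the exponential of coordinate $b$ of
\[
f_{k,l}\bigl(x_k+\ln(1-\eta)\,\mathbf e_a\bigr),
\]
where $\mathbf e_a$ is a unit coordinate vector. By (S1), $\pi_\eta\ge\exp(-K-1)$.

\begin{lemma}\label{lem:coins}
Consider a stable recurrence. Suppose that a logarithmic-space PTM, given the input, $(k,l,a,b)$ and a dyadic $\eta$ of $O(\log n)$ bits, halts in expected exponential time and accepts with probability exactly $\pi_\eta(k,l,a,b)$. Then an approximation within $1/10$ of any coordinate of $x_T$ is computed canonically by a logarithmic-space PTM in expected exponential time. If the first PTM runs in polynomial time, then it is also computed canonically by a polynomial-time logarithmic-space PostPTM.
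\end{lemma}

\begin{proof}
Let $\pi$ be one of the numbers $\pi_\eta(k,l,a,b)$. Let $\theta\in(0,1]$ be a floating-point number with $O(\log n)$ bits of mantissa and of exponent. A \emph{trial} tosses a fair coin. On heads it succeeds with probability $\pi$, by running the given PTM. On tails it succeeds with probability $\theta$, by comparing random bits with the digits of $\theta$. Conditioned on success, the trial shows heads with probability $\pi/(\pi+\theta)$.

Assume for now that coins of these biases are available. For any inverse polynomial $\delta$, polynomially many tosses distinguish $\pi\ge(1+\delta)\theta$ from $\pi\le(1-\delta)\theta$ with exponentially small error. Scanning the values of $\theta$ therefore estimates $\ln\pi$ to any inverse-polynomial accuracy. For $\eta=0$ this estimates $x_l(b)$. For $\eta>0$ and $\lambda=-\ln(1-\eta)$, condition (S1) gives
\[
\left|\frac{\ln\pi_0(k,l,a,b)-\ln\pi_\eta(k,l,a,b)}{\lambda}-J_{k,l}(b,a)\right|\le\frac\lambda2 .
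\]
Taking $\eta$ to be a small inverse polynomial, we can thus estimate every table entry to within $h/3$ and answer every valid query. Now apply Lemmas~\ref{lem:shift} and~\ref{lem:smooth} with $H\ge20$, amplifying as in Section~\ref{sub:qtm}. The output is never $\bot$, because $\|X_t\|\le K$. We obtain the desired canonical approximation from a polynomial-time logarithmic-space machine with biased coins.

A PTM implements each biased coin by repeating the trial until it succeeds, which takes expected exponential time.

A PostPTM needs more care, since post-selection could favour runs that request certain coins. There are only polynomially many kinds of coin. Pad the computation so that every run makes the same number $N$ of requests. At each request, perform one trial of \emph{every} kind, enter the non-postselecting state if any of them fails, and keep only the requested outcome. Let $c>0$ be the probability that all trials of one request succeed. It does not depend on the history. Each run of the machine with biased coins is then reproduced with $c^N$ times its probability, so the conditional distribution is exactly the intended one.
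\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
In both cases the input contains an $m\times m$ row-stochastic matrix $P$ with entries in $\{0,1/2,1\}$, where $m\ge4$ is a power of two. It also names three distinct states $\start,\acc,\rej$, of which the last two are absorbing. The configuration matrix of a logarithmic-space machine can be brought to this form by a logarithmic-space transducer. Let $P_\gamma$ be the chain that jumps to a uniformly random state with probability $\gamma$, and otherwise follows $P$.

We use the following observation. Let $g(x)=\ln\sum_\nu c_\nu\exp\langle\alpha_\nu,x\rangle$, with $c_\nu>0$ and $0/1$ vectors $\alpha_\nu$. The first and second partial derivatives of $g$ are means and covariances of $0/1$ random variables. They lie in $[0,1]$ and $[-1/4,1/4]$, respectively. Hence $g$, and any difference of two such functions, obeys the derivative bounds in (S1).

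Condition (S2) will hold because each $f_k$ below is built from explicit sums of polynomially many exponentials. After factoring out the largest term of a sum, it is enough to evaluate $\exp$ and $\ln$ to $O(\log n)$ bits.

\medskip\noindent\emph{Post-selection.}
The input also contains $1^T$ with $T\ge2$. Put $\gamma=2^{-4T}$. Let $v_0$ be the distribution that is uniform with probability $\gamma$ and concentrated on $\start$ otherwise. Put $v_{k+1}=v_kP_\gamma$ and $x_k=\ln v_k$, entrywise. Then
\[
f_{k,l}(x)=\ln\bigl(\exp(x)\,P_\gamma^{\,l-k}\bigr).
\]
All entries of $v_k$ lie in $[\gamma/m,1]$, so by the observation the recurrence is stable with $K=4T+m$. The number $\pi_\eta(k,l,a,b)$ is the probability that the chain is alive and in state $b$ at time $l$, if it is killed with probability $\eta$ when it is in state $a$ at time $k$. This experiment takes polynomial time. By Lemma~\ref{lem:coins}, the following language is in $\cl{PostBPL}$: accept if the canonical approximation of $x_T(\acc)$ exceeds that of $x_T(\rej)$.

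For hardness, let $P$ describe a PostPTM that halts within $T$ steps. Let $p_{\acc}$ and $p_{\rej}$ be its probabilities before conditioning. On a yes-instance, $p_{\acc}\ge2p_{\rej}$ and $p_{\acc}\ge2^{-T}$. The random jumps change each probability by at most $(T+1)\gamma\le2^{-T}/10$. Hence $v_T(\acc)\ge\frac32v_T(\rej)$. Since $\ln\frac32>\frac2{10}$, the input is accepted. No-instances are symmetric.

\medskip\noindent\emph{No time bound.}
Put $\gamma=2^{-4m}$ and $T=m-3$. Number the states so that $\start,\acc,\rej$ are the last three, and let $S_k=\{k+1,\ldots,m\}$. For distinct $i,j\in S_k$, let $W_k(i,j)$ be the probability that the chain $P_\gamma$, started at $i$, makes its next visit to $S_k$ at $j$. Then $W_0(i,j)=P_\gamma(i,j)$, and eliminating state $k$ gives
\begin{equation}\label{eq:elim}
W_k(i,j)=W_{k-1}(i,j)+\frac{W_{k-1}(i,k)\,W_{k-1}(k,j)}{\sum_{c>k}W_{k-1}(k,c)} .
\end{equation}
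Let $x_k=\ln W_k$, and let $f_{k-1}$ be the map \eqref{eq:elim} in logarithmic coordinates. All entries of $W_k$ lie in $[\gamma/m,1]$, so we can take $K=5m$.

To bound the derivatives of $f_{k,l}$, take arbitrary positive weights $W_k$. Since \eqref{eq:elim} is homogeneous of degree one, we may scale them and add self-loops to obtain a Markov chain on $S_k$. With $V=S_k\setminus S_l$, iterating \eqref{eq:elim} gives
\[
W_l(i,j)=W_k(i,j)+\sum_{c\in V}W_k(i,c)\,\Pr[\text{the chain from $c$ first enters $S_l$ at $j$}].
\]
Consider the forests in which every vertex of $V$ has one outgoing edge and all paths end in $S_l$. The weight of a forest is the product of its edge weights. By the matrix-tree theorem for forests \cite{Cha82}, the probability above is the total weight of the forests in which $c$ leads to $j$, divided by the total weight of all these forests. As $i\notin V$, it follows that $W_l(i,j)$ is a ratio of two multilinear polynomials in the weights $W_k$ with nonnegative coefficients. The observation now shows that the recurrence is stable.

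A coordinate $a$ of $x_k$ is a pair $(i_0,j_0)$, and a coordinate $b$ of $x_l$ is a pair $(i,j)$. Watch $P_\gamma$ only at its visits to $S_k$, and cancel each move from $i_0$ to $j_0$ with probability $\eta$, staying at $i_0$ instead. Then $\pi_\eta(k,l,a,b)$ is the probability that this modified chain, started at $i$, makes its next visit to $S_l$ at $j$. The experiment needs to store only the current state and the last state visited in $S_k$. Each step of $P_\gamma$ ends it with probability at least $\gamma/(2m)$, so its expected time is at most exponential. By Lemma~\ref{lem:coins}, the following language is in $\cl{BPL(exp)}$: accept if the canonical approximation of $x_T(\start,\acc)$ exceeds that of $x_T(\start,\rej)$.

For hardness, suppose that $P$ reaches $\acc$ from $\start$ with probability at least $2/3$. From any state that can reach $\acc$, the chain $P$ does so within $m$ steps with probability at least $2^{-m}$. So the probability that $\acc$ is first reached after time $\tau=m4^m$ is at most $\exp(-2^m)$. A random jump occurs by time $\tau$ with probability at most $m4^{-m}$. Since $m\ge4$, the chain $P_\gamma$ reaches $\acc$ before $\rej$ with probability at least $3/5$. This probability equals
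\[
\frac{W_T(\start,\acc)}{W_T(\start,\acc)+W_T(\start,\rej)} .
\]
Hence $W_T(\start,\acc)\ge\frac32W_T(\start,\rej)$, and the input is accepted. No-instances are again symmetric.
\end{proof}

\begin{corollary}
Theorem~\ref{thm:hierarchy} also holds for bounded-error PostPTMs, with time exponential in the space bound, and for bounded-error PTMs with no time bound.
\end{corollary}

\begin{proof}
Repeat the proof of Theorem~\ref{thm:hierarchy} with $U$ replaced by the corresponding language from Theorem~\ref{thm:classical}. In place of Theorem~\ref{thm:reduction}, use the transducer that outputs the configuration matrix restricted to space $b$, together with $T=2^b$ in the post-selected case.
\end{proof}

Le Gall, Nishimura and Yakary{\i}lmaz \cite{LNY21} asked whether $\cl{BPL(exp)}\subseteq\cl{PostBPL}$. By Theorem~\ref{thm:classical}, this question is equivalent to its promise version, and to the membership of a single language in $\cl{PostBPL}$. It remains open. We also do not know whether the one-sided class $\cl{RQL}$ has a complete language. Our method does not apply to it, because a wrong answer to a valid query can cause an error on either side.

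\end{document}
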